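\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{claim*}{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title[Avoidable patterns in locally dense colourings]{Avoidable patterns in locally dense colourings: the multicolour Erd\H{o}s--Hajnal conjecture is false}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We disprove the multicolour Erd\H{o}s--Hajnal conjecture for every number of colours $r\geq 3$. We construct $r$-colourings of $K_n$ which avoid a fixed pattern on at most four vertices and in which every set of $2^{C\sqrt{\log n\log\log n}}$ vertices spans all $r$ colours. This is tight up to the factor $\sqrt{\log\log n}$ in the exponent. For two colours, we disprove a conjecture of Conlon, Fox and Sudakov on unbalanced monochromatic complete bipartite graphs, and show that it holds for a pattern exactly when the pattern has no monochromatic triangle.
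\end{abstract}
\maketitle

\section{Introduction}

By Ramsey's theorem, every edge-colouring of a large complete graph with $r$ colours contains a large monochromatic clique. No other pattern can be guaranteed, since the colouring might use only one colour. It is therefore natural to ask which patterns become unavoidable when all colours are well represented.

Cutler and Mont\'agh~\cite{CM} and Fox and Sudakov~\cite{FS} answered this for $2$-colourings with at least $\eps n^2$ edges of each colour. Kam\v{c}ev and M\"uyesser~\cite{KM} found the unavoidable patterns when both colours have large minimum degree, and Gir\~ao and Munh\'a Correia~\cite{GM} showed that these patterns, with parts of size $t$, appear as soon as $n\geq\eps^{-Ct}$. In these results only a few types of pattern are forced, because the conditions still allow huge monochromatic sets. How evenly must the colours be distributed in order to force \emph{every} pattern? Two conjectures propose an answer, and we show that both are false.

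The first was made by Erd\H{o}s and Hajnal~\cite{EH} in 1989 (see also~\cite{FGP}). It states that for every $r$-coloured complete graph $F$ there is $\eps>0$ such that, for large $n$, every $r$-colouring of $K_n$ in which each set of at least $n^{\eps}$ vertices spans all $r$ colours contains a copy of $F$. The case $r=2$ is the usual Erd\H{o}s--Hajnal conjecture. Erd\H{o}s and Hajnal proved the statement for all $r$ with $2^{\eps\sqrt{\log n}}$ in place of $n^\eps$. For $r=2$, Buci\'c, Nguyen, Scott and Seymour~\cite{BNSS} improved this to $2^{\eps\sqrt{\log n\log\log n}}$. The conjecture holds for the rainbow triangle when $r=3$, where Fox, Grinshpun and Pach~\cite{FGP} obtained tight bounds. Axenovich, Riasanovsky and Weber~\cite{ARW} studied the effect of colours that do not appear in $F$, and reduced the conjecture to the case where there is at most one such colour.

Say that a set of vertices \emph{splits} if it can be partitioned into two non-empty sets so that all edges between them have the same colour. A coloured complete graph is \emph{decomposable} if every set of at least two of its vertices splits. Our main result is the following.

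\begin{theorem}\label{thm:1}
For every $r\geq 3$ there is $C$ such that, for all large $n$, the edges of $K_n$ can be coloured with $0,1,\dots,r-1$ so that the following hold.
\begin{enumerate}[(i)]
\item Every set of at least $2^{C\sqrt{\log n\log\log n}}$ vertices spans all $r$ colours.
\item Every complete subgraph with no edge of colour $0$ is decomposable.
\end{enumerate}
\end{theorem}

\noindent In particular, this colouring has no $K_4$ in which colours $1$ and $2$ each form a path with three edges. If $r\geq4$, it has no triangle with colours $1,2,3$. So the multicolour Erd\H{o}s--Hajnal conjecture fails for every $r\geq3$. Moreover, the bound $2^{\eps\sqrt{\log n}}$ of Erd\H{o}s and Hajnal is best possible up to the factor $\sqrt{\log\log n}$ in the exponent. The theorem also settles the conjecture for all patterns that miss a colour.

\begin{corollary}\label{cor:1}
Let $r\geq3$ and suppose that one of the $r$ colours does not appear in $F$. Then the multicolour Erd\H{o}s--Hajnal conjecture holds for $F$ if and only if $F$ is decomposable.
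\end{corollary}

The second conjecture concerns two colours and is due to Conlon, Fox and Sudakov~\cite{CFS}. In the form studied in~\cite{CFSSS}, it states that for every $2$-coloured complete graph $F$ there is $\eps>0$ such that, for large $n$, every $2$-colouring of $K_n$ with no monochromatic $K_{n^\eps,\eps n}$ contains a copy of $F$. Erd\H{o}s, Hajnal and Pach~\cite{EHP} proved this with $K_{n^\eps,n^\eps}$ in place of $K_{n^\eps,\eps n}$. Chudnovsky, Fox, Scott, Seymour and Spirkl~\cite{CFSSS} proved the sparse case for a class of triangle-free graphs (see Lemma~\ref{lem:cfsss}) and left open the case of a triangle. We show that the triangle is a counterexample.

\begin{theorem}\label{thm:2}
There is $C$ such that, for all large $n$, there is a red/blue colouring of $K_n$ with no red triangle and no monochromatic $K_{a,b}$ with $a\geq 2^{C(\log n)^{3/4}}$ and $b\geq 2^{-(\log n)^{1/4}}n$.
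\end{theorem}

\noindent Together with~\cite{CFSSS}, this determines all the unavoidable patterns.

\begin{corollary}\label{cor:2}
The Conlon--Fox--Sudakov conjecture holds for $F$ if and only if $F$ has no monochromatic triangle. In particular, it fails for every pattern on at least six vertices.
\end{corollary}

\section{Preliminaries}
\subsection{Notation}
Logarithms are to base $2$, and we omit floors and ceilings when they do not matter. For a tuple $x=(x_1,\dots,x_M)$ and $C\subseteq[M]$, we write $x_C$ for the restriction of $x$ to $C$, regarded as a function with domain $C$.

\subsection{Standard tools}
\begin{lemma}[Chernoff bound]\label{lem:chernoff}
Let $X$ be a binomial random variable with mean at most $\mu$. Then $\Prob[X\geq2\mu]\leq e^{-\mu/3}$, and $\Prob[X\geq s]\leq 2^{-s}$ for $s\geq6\mu$.
\end{lemma}

\begin{lemma}[Kleitman and Winston~\cite{KW}]\label{lem:kw}
Let $G$ be a graph on $\Omega$, let $R>1$, and suppose that every $X\subseteq\Omega$ with $|X|\geq R$ contains a vertex with at least $\theta|X|$ neighbours in $X$. Let $f=\lceil\theta^{-1}\ln|\Omega|\rceil$. Then to each $S\subseteq \Omega$ with $|S|\leq f$ one can assign a set $Z(S)$ of size at most $R+f$, so that every independent set $A$ satisfies $S\subseteq A\subseteq Z(S)$ for some such $S$.
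\end{lemma}
\begin{proof}
Start with $X=\Omega$ and $S=\varnothing$. While $|X|\geq R$, take a vertex $v$ of maximum degree in $G[X]$, breaking ties by a fixed order, and delete it from $X$. If $v\in A$, also add $v$ to $S$ and delete its neighbours from $X$. Each addition to $S$ multiplies $|X|$ by at most $1-\theta$, so $|S|\leq f$. Running the process with $S$ in place of $A$ gives the same final set $X$, so we may put $Z(S)=S\cup X$. For sets $S$ that never arise, put $Z(S)=S$.
\end{proof}

\noindent Both of our colourings are random samples of a larger structure, an idea which goes back to Alon and R\"odl~\cite{AR}. We use it in the following form.

\begin{lemma}\label{lem:sample}
Suppose that each $S\subseteq\Omega$ with $|S|\leq f$ is assigned a set $Z(S)\subseteq\Omega$ of size at most $p|\Omega|$, and let $s\geq 6pn$. Choose $\omega_1,\dots,\omega_n\in\Omega$ uniformly and independently, and write $\omega(J)=\{\omega_j:j\in J\}$. With probability at least $1-(n+1)^f2^{-s}$, for every $J\subseteq[n]$ with $|J|\leq f$, fewer than $s$ indices $i\notin J$ satisfy $\omega_i\in Z(\omega(J))$.
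\end{lemma}
\begin{proof}
For each $J$, condition on $(\omega_j)_{j\in J}$ and apply Lemma~\ref{lem:chernoff}. Then take a union bound.
\end{proof}

\begin{lemma}\label{lem:hit}
Let $Y\subseteq\mathbb F_2^D\setminus\{0\}$ have size at least $\delta2^D$, and let $(\beta_1,\dots,\beta_h)$ be a uniformly random linearly independent tuple in $\mathbb F_2^D$. For any $t$ distinct non-empty subsets of $[h]$, the probability that none of the corresponding $t$ sums of the $\beta_i$ lies in $Y$ is at most $1/(\delta t)$.
\end{lemma}
\begin{proof}
Any two of the sums form a uniformly random pair of distinct non-zero vectors. So the number of sums in $Y$ has mean at least $\delta t$ and variance at most its mean. Apply Chebyshev's inequality.
\end{proof}

\noindent The last two results are needed only for the positive half of Corollary~\ref{cor:2}.

\begin{lemma}[R\"odl~\cite{Rodl}]\label{lem:rodl}
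For every graph $H$ and $\delta>0$ there is $\gamma>0$ such that every $n$-vertex graph with no induced $H$ has an induced subgraph on at least $\gamma n$ vertices with edge density at most $\delta$ or at least $1-\delta$.
\end{lemma}

\begin{lemma}[\cite{CFSSS}]\label{lem:cfsss}
Let $H$ be a triangle-free graph whose vertex set is the union of an independent set and a set inducing maximum degree at most one. There is $\eps>0$ such that every graph on $n>1$ vertices with no induced $H$ has either a vertex of degree at least $\eps n$, or disjoint sets of sizes at least $\eps n^\eps$ and $\eps n$ with no edges between them.
\end{lemma}

\section{Proof of Theorem \ref{thm:1}}

Our vertices will be cliques in a random graph $\Gamma$. As in the construction of Frankl and Wilson~\cite{FW}, the colour of a pair is a residue of the size of its intersection. However, we give colour $0$ to every pair for which $\Gamma$ has an edge between the two unshared parts. This forces the remaining intersections to be nested, which gives (ii). The main work is to show that every large family of cliques still sees each residue often.

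Let $k=r-1\geq2$, let $n$ be large, and let $M$ be the least integer with $M^{8M^2}\geq n$. Put
\[
\kappa=M^4,\qquad W=\kappa^{2M}=M^{8M},\qquad N=W^{4k},\qquad R=N^{(1-1/(2k))M}.
\]
Note that $n\leq W^M$ and $N^M=W^{2M}R$. Let $V_1,\dots,V_M$ be disjoint sets of size $N$.

\begin{lemma}\label{lem:gamma}
There is an $M$-partite graph $\Gamma$ with parts $V_1,\dots,V_M$ such that the following hold.
\begin{enumerate}[(a)]
\item If $i\neq j$, and $u\in V_i$ and $v\in V_j$ are independent random vertices, each taking every value with probability at most $1/\kappa$, then $\Prob[uv\in E(\Gamma)]\leq 1/(4M^2)$.
\item The set $\Omega$ of tuples in $V_1\times\dots\times V_M$ which form a clique has size at least $W^MR$.
\end{enumerate}
\end{lemma}
\begin{proof}
Include each possible edge independently with probability $p=1/(8M^2)$. A distribution with all probabilities at most $1/\kappa$ is a convex combination of uniform distributions on sets of size $\kappa$. So (a) holds provided that any two sets of size $\kappa$ in different parts have at most $2p\kappa^2$ edges between them. By Lemma~\ref{lem:chernoff}, this fails with probability at most
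\[
M^2N^{2\kappa}e^{-p\kappa^2/3}=\exp\big(O(M^5\log M)-M^6/24\big)\leq \tfrac12M^{-2M^2}.
\]
On the other hand, $\E|\Omega|=N^Mp^{\binom M2}\geq N^MM^{-2M^2}$, and always $|\Omega|\leq N^M$. Hence some outcome satisfying (a) has $|\Omega|\geq\frac12N^MM^{-2M^2}\geq N^MW^{-M}=W^MR$.
\end{proof}

\noindent Fix such a graph. For $x,y\in\Omega$, let $I(x,y)=\{i:x_i=y_i\}$. Call a pair of distinct $x,y\in\Omega$ \emph{clean} if there are no $i,j\notin I(x,y)$ with $x_iy_j\in E(\Gamma)$. Give a clean pair the colour $c\in\{1,\dots,k\}$ with $c\equiv|I(x,y)|\pmod k$, and give all other pairs colour $0$.

\begin{lemma}\label{lem:split}
If $|Q|\geq2$ and all pairs in $Q\subseteq\Omega$ are clean, then $Q$ splits.
\end{lemma}
\begin{proof}
First, for any $x,y,z\in Q$, one of $I(x,z)$ and $I(y,z)$ contains the other. Indeed, suppose that $i\in I(x,z)\setminus I(y,z)$ and $j\in I(y,z)\setminus I(x,z)$. Then $i\neq j$ and $i,j\notin I(x,y)$. But $x_iy_j=z_iz_j$ is an edge of $\Gamma$, since $z$ is a clique. So the pair $x,y$ is not clean, a contradiction.

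Now fix $z\in Q$ and let $I$ be the smallest member of the chain $\{I(x,z):x\in Q\}$. Let $Q'=\{x\in Q:I(x,z)=I\}$, which is non-empty and does not contain $z$. Take $x\in Q'$ and $y\in Q\setminus Q'$. The sets $I(x,y)$ and $I(z,y)$ are nested, and their intersection is $I(x,z)\cap I(y,z)=I$. As $I(z,y)\neq I$, we get $I(x,y)=I$. Thus all pairs between $Q'$ and $Q\setminus Q'$ have the same colour.
\end{proof}

\noindent Say that a distribution on $\Omega$ is \emph{spread with core $C\subseteq[M]$} if $x_C$ is constant and, for each $i\notin C$, the coordinate $x_i$ takes every value with probability at most $1/\kappa$. A non-empty set is spread if the uniform distribution on it is. The next lemma is the heart of the proof. It is in the spirit of the theorems on restricted intersections of Deza, Erd\H{o}s and Frankl~\cite{DEF} and F\"uredi~\cite{Fur}, and the removal of spread pieces follows~\cite{ALWZ,KZ}. What we need in addition is to lose only a factor $N^k$, whose exponent does not depend on $M$.

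\begin{lemma}\label{lem:key}
Let $X\subseteq\Omega$ with $|X|\geq R$ and let $c\in[k]$. There is a spread distribution $\nu$ on $X$ whose core has size congruent to $c$ modulo $k$, and such that $\nu(x)\leq N^k/|X|$ for all $x$.
\end{lemma}
\begin{proof}
Suppose not. We shall deduce that $|X|<R$. Let $\delta=1/(4M^k)$.

For each $T\subseteq[M]$ of size $k-1$, we cut most of $X$ into spread pieces as follows. Partition $X$ into \emph{fibres} according to the value of $x_T$, and discard the fibres of size less than $\delta N^{1-k}|X|$. Any non-empty subset $Y$ of a fibre contains a spread set of size at least $\kappa^{-M}|Y|$ whose core contains $T$. To find it, start with $C=T$. As long as some coordinate $i\notin C$ takes one value on more than a $1/\kappa$ fraction of the current set, restrict to that value and add $i$ to $C$.

From each remaining fibre, remove such spread sets one after another until less than a $\delta$ fraction of the fibre is left, and discard the rest. Call the removed sets, together with their cores, the \emph{$T$-pieces}. Each of them contains at least a $\delta\kappa^{-M}$ fraction of its fibre. Therefore,
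\begin{itemize}
\item there are at most $N^{k-1}\kappa^M/\delta$ $T$-pieces;
\item every $T$-piece has size at least $\delta^2\kappa^{-M}N^{1-k}|X|\geq N^{-k}|X|$.
\end{itemize}
At most $2\delta|X|$ elements are discarded for each $T$. So the set $X^*$ of elements which lie in a $T$-piece for every $T$ has size at least $|X|/2$.

The \emph{kernel} of a piece with core $C$ is the common value of $x_C$ on it. For $i\in T$, partition the set of kernels of $T$-pieces into \emph{$i$-lines}, where two kernels are on the same $i$-line if they have the same core $C$ and agree on $C\setminus\{i\}$.

\begin{claim*}
For each $T$, the kernels of $T$-pieces can be given directions in $T$ so that, for every $i\in T$, each $i$-line contains fewer than $\kappa$ kernels of direction $i$.
\end{claim*}
\begin{proof}
As long as some $i$-line contains at least one but fewer than $\kappa$ kernels without a direction, give these kernels direction $i$. Each line is used at most once, so we are done if every kernel receives a direction. Otherwise the set $U$ of kernels left over is non-empty, and every line which meets $U$ does so in at least $\kappa$ kernels.

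Fix a kernel in $U$, with core $C$ say. Since $|T|=k-1$, there is $J\subseteq T$ with $|C\setminus J|\equiv c\pmod k$. For each $i\in J$ in turn, replace the current kernel by a uniformly random member of $U$ on its $i$-line. Finally, take a $T$-piece with the resulting kernel and let $x$ be a uniformly random element of it.

Clearly $x_{C\setminus J}$ is constant. For $i\in J$, the value of $x_i$ is decided in the step for $i$, where it is uniform on at least $\kappa$ values given the earlier steps. For $i\notin C$, the coordinate $x_i$ takes each value with probability at most $1/\kappa$ because all the pieces involved are spread with core $C$. Hence the distribution of $x$ is spread with core $C\setminus J$. As it is a mixture of uniform distributions on sets of size at least $N^{-k}|X|$, this contradicts our assumption.
\end{proof}

\noindent We now count $X^*$. For $0\leq m\leq M$, let $g(m)$ be the largest number of elements of $X^*$ which agree on some set of $M-m$ coordinates. We show by induction on $m$ that
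\begin{equation}\label{eq:count}
g(m)\leq N^k\lambda^m,\qquad\text{where }\lambda=WN^{1-1/k}.
\end{equation}
This is trivial for $m\leq k$. Let $m>k$, and consider the elements $x\in X^*$ with prescribed values on a set $P$ of $M-m$ coordinates. Fix a set $T$ of size $k-1$ disjoint from $P$, and let $C$ denote the core of the $T$-piece containing $x$. We count two types of elements separately.

First consider those $x$ with $C\subseteq P\cup T$. There are at most $2^Mk$ choices for $C$ and the direction $i$ of the kernel $x_C$, and at most $N^{k-2}$ choices for $x_{T\setminus\{i\}}$. These choices determine $x_{C\setminus\{i\}}$, so by the claim they leave fewer than $\kappa$ choices for $x_i$. Since $\lambda^{k-1}\geq WN^{k-2}$, the number of such $x$ is at most
\[
2^Mk\kappa N^{k-2}\,g(m-k+1)\leq 2^Mk\kappa N^{k-2}\cdot N^k\lambda^{m-k+1}\leq\tfrac12N^k\lambda^m.
\]
Next consider those $x$ with $C\not\subseteq P\cup T$. Choosing the $T$-piece of $x$ determines at least $k$ coordinates outside $P$. Since $\lambda^k\geq WN^{k-1}$, the number of such $x$ is at most
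\[
N^{k-1}(\kappa^M/\delta)\cdot N^k\lambda^{m-k}\leq\tfrac12N^k\lambda^m.
\]
This proves \eqref{eq:count}. Finally, $\lambda=N^{1-3/(4k)}$ and $M$ is large, so
\[
|X|\leq2g(M)\leq 2N^{k}N^{(1-3/(4k))M}<R,
\]
which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $X\subseteq\Omega$ with $|X|\geq R$ and let $c\in[k]$. Then at least $\frac12N^{-2k}|X|^2$ ordered pairs in $X$ have colour $c$.
\end{lemma}
\begin{proof}
Let $\nu$ be given by Lemma~\ref{lem:key}, with core $C$. As $N^k/|X|<1$, we have $C\neq[M]$. Sample $x$ and $y$ independently from $\nu$. The probability that $x_i=y_i$ for some $i\notin C$ is at most $M/\kappa\leq1/4$. By Lemma~\ref{lem:gamma}(a), the probability that $x_iy_j\in E(\Gamma)$ for some $i,j\notin C$ is at most $1/4$. So with probability at least $1/2$, the pair is clean and $I(x,y)=C$, in which case it has colour $c$. Each ordered pair is sampled with probability at most $N^{2k}/|X|^2$, and the lemma follows.
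\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Choose $\omega_1,\dots,\omega_n\in\Omega$ uniformly and independently. Give the edge $ij$ of $K_n$ the colour of the pair $\omega_i,\omega_j$, or colour $0$ if $\omega_i=\omega_j$. Property (ii) holds by Lemma~\ref{lem:split}.

Fix $c\in[k]$. By Lemma~\ref{lem:dense}, we may apply Lemma~\ref{lem:kw} to the graph of colour $c$ on $\Omega$, with $\theta=\frac12N^{-2k}$. Here $f\leq N^{2k}M^3$, and each set $Z(S)$ has size at most $2R\leq2|\Omega|/n$ by Lemma~\ref{lem:gamma}(b). Let $s=N^{2k+1}$, so that $(n+1)^f2^{-s}<1/k$. Then we can fix an outcome for which the conclusion of Lemma~\ref{lem:sample} holds for all $c\in[k]$.

Suppose that $A\subseteq[n]$ spans no edge of colour $c\in[k]$. Then $\omega(A)$ is independent in colour $c$, so $\omega(A)\subseteq Z(\omega(J))$ for some $J\subseteq A$ with $|J|\leq f$. Hence $|A|<s+f\leq2s$.

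It remains to deal with colour $0$. We claim that a set $A$ spanning no edge of colour $0$ has subsets $A_1,A_2$ with $|A_1||A_2|\geq|A|$ such that $A_c$ spans no edge of colour $c$. This is clear if $|A|\leq1$. Otherwise $A$ splits into $A'$ and $A''$ by (ii), and by symmetry we may assume that the colour between them is not $1$. Apply induction to both parts, let $A_1=A_1'\cup A_1''$, and let $A_2$ be the larger of $A_2'$ and $A_2''$. This proves the claim, and so $|A|<4s^2$.

Thus every set of $4s^2=2^{O(M\log M)}$ vertices spans all $r$ colours. By the choice of $M$ we have $M^2\log M=\Theta(\log n)$, so $M\log M=\Theta(\sqrt{\log n\log\log n})$. This gives (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
Name the missing colour $0$. If $F$ is not decomposable, then Theorem~\ref{thm:1} is a counterexample. For decomposable $F$ we use induction and the substitution argument of Alon, Pach and Solymosi~\cite{APS}. The case of one vertex is trivial. Otherwise, by repeatedly splitting and passing to a part with at least two vertices, we find two vertices $u,v$ which every other vertex of $F$ sees in the same colour. Suppose that $F-v$ has $h$ vertices and satisfies the conjecture with the constant $\eps'$.

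Let $\eps=\min\{\eps'/(2h),1/4\}$, and suppose that every set of at least $n^\eps$ vertices of $K_n$ spans all colours. Then every set of $m=\lceil n^{1/(2h)}\rceil$ vertices contains $F-v$, so there are at least $(n/m)^h$ labelled copies of $F-v$. At least $n/m^h\geq n^{1/4}$ of them agree on all vertices other than $u$. Two of the corresponding images of $u$ are joined in the colour of $uv$, which gives a copy of $F$.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}

We build a directed graph in which every large set sends many arcs to almost every vertex. Two of its defining conditions exclude transitive triangles, and the other three exclude cyclic ones.

Let $n$ be large and let $m$ be the least integer with $2^{m^4/2}\geq n$. Put
\begin{gather*}
K=m^4,\quad D=6m^3,\quad d=m^2,\quad h=2m^2,\quad w=4m,\\
\ell=2^{3m},\quad q=2^{9m},\quad \eta=2^{-2m},
\end{gather*}
and equip $V=\mathbb F_2^D$ with the standard dot product. In this section, $\Omega$ is the set of all tuples $x=(z,S,a,b,\Lambda_1,\dots,\Lambda_m)$, where $z\in[q]$, $S\in[q]^\ell$, $a\in V^d$, $b\in V^h$ is linearly independent, and each $\Lambda_j$ is a $w$-dimensional subspace of $V$. We mark the components of $x'$ with primes, and write $x\to x'$ if all of the following hold.
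\begin{enumerate}[(R1)]
\item $z'$ is an entry of $S$.
\item $S$ and $S'$ have no entry in common.
\item Some entry of $a$ is the sum of an odd number of entries of $b'$.
\item For each $j\in[m]$, some $\lambda\in\Lambda_j'$ satisfies $\lambda\cdot\beta=1$ for all entries $\beta$ of $b$.
\item For some $j\in[m]$, the space $\Lambda_j$ is orthogonal to all entries of $a'$.
\end{enumerate}
By (R2) there are no loops. Let $G$ be the graph on $\Omega$ in which $x$ and $x'$ are adjacent if $x\to x'$ or $x'\to x$.

\begin{lemma}\label{lem:triangle}
$G$ is triangle-free.
\end{lemma}
\begin{proof}
Choose one arc for each edge of a triangle. If $x\to x'$, $x\to x''$ and $x'\to x''$, then by (R1) $z''$ is an entry of both $S$ and $S'$, contradicting (R2). Otherwise, the triangle has the form $x\to x'\to x''\to x$. By (R3), some entry $v$ of $a$ is a sum of an odd number of entries of $b'$. By (R4), every $\Lambda_j''$ then contains a vector $\lambda$ with $\lambda\cdot v=1$. This contradicts (R5) for the arc $x''\to x$.
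\end{proof}

\noindent Regard (R4) as $m$ conditions, one for each $j$. Then each of the $m+4$ conditions involves exactly one component of $x'$, and different conditions involve different components.

\begin{lemma}\label{lem:each}
Let $X\subseteq\Omega$ with $|X|\geq2^{-K}|\Omega|$, and let $x\in X$ be uniformly random. Fix one of the $m+4$ conditions. For all but an $\eta$ fraction of the values of the relevant component of $x'$, the condition holds with probability at least
\[
\frac1{2q},\qquad \frac12,\qquad 2^{-D-1},\qquad 2^{-h-1},\qquad \frac{2^{-wd}}{4m}
\]
in the cases \textup{(R1)}, \dots, \textup{(R5)}, respectively.
\end{lemma}
\begin{proof}
We repeatedly use that every event has probability at most $2^K$ times its probability under the uniform distribution on $\Omega$.

(R1). Let $T$ be the set of elements of $[q]$ which are entries of $S$ with probability less than $1/(2q)$. With probability at least $1/2$, no entry of $S$ lies in $T$. So $1/2\leq2^K(1-|T|/q)^\ell$, and hence $|T|/q\leq(K+1)/\ell\leq\eta$.

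(R2). Each $S$ shares an entry with at most an $\ell^2/q\leq\eta/2$ fraction of all $S'$. Apply Markov's inequality.

(R3). Let $Y$ be the set of non-zero vectors which are entries of $a$ with probability at least $2^{-D-1}$. With probability at least $1/2$, all entries of $a$ lie in $Y\cup\{0\}$. So $1/2\leq2^K((|Y|+1)/2^D)^d$, which gives $|Y|\geq2^{D-m^2-2}$. By Lemma~\ref{lem:hit}, for all but a $2^{m^2+2}/2^{h-1}\leq\eta$ fraction of the tuples $b'$, some sum of an odd number of entries of $b'$ lies in $Y$. Every such $b'$ is as required.

(R4). For $\lambda\in V$, let $\phi(\lambda)$ be the probability that $\lambda\cdot\beta=1$ for all entries $\beta$ of $b$. For uniform $\lambda$ we have $\E\phi=2^{-h}$. We also have $\E\phi^2\leq\E\,2^{-\rho}$, where $\rho$ is the dimension of the span of $b$ and an independent copy $\tilde b$.

Fix $b$, and suppose for a moment that $\tilde b$ is uniform on $V^h$. Each entry of $\tilde b$ then lies in the span of $b$ and the earlier entries with conditional probability at most $2^{2h-D}$. So $\rho\leq2h-m$ with probability at most $2^h2^{(2h-D)m}$. At least half of the tuples in $V^h$ are linearly independent, so for the true distribution of $\tilde b$ we get
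\[
\Prob[\rho\leq2h-m]\leq2^{K+1}2^h2^{(2h-D)m}\leq2^{-2h}.
\]
Hence $\E\phi^2\leq2^{m+1-2h}$. By the Paley--Zygmund inequality, $Y=\{\lambda:\phi(\lambda)\geq2^{-h-1}\}$ has size at least $2^{-m-3}2^D$, and clearly $0\notin Y$. By Lemma~\ref{lem:hit}, all but a $2^{m+3}/(2^w-1)\leq\eta$ fraction of the $w$-dimensional subspaces meet $Y$, and every such subspace is as required.

(R5). Let $t=m^3+1$. Call a $w$-dimensional subspace \emph{$j$-heavy} if it equals $\Lambda_j$ with more than $2^t$ times the uniform probability. At most a $2^{-t}$ fraction of these subspaces are $j$-heavy, so the probability that $\Lambda_j$ is $j$-heavy for every $j$ is at most $2^{K-mt}\leq1/2$. Hence there is $j$ such that $\Lambda_j$ is not $j$-heavy with probability at least $1/(2m)$. Let $\pi$ be the distribution of $\Lambda_j$ conditioned on this event. It is at most $2m2^t$ times the uniform distribution. So two independent samples from $\pi$ intersect non-trivially with probability at most $2m2^t2^{2w-D}$.

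Let $\psi(a')$ be the probability that a sample from $\pi$ is orthogonal to all entries of $a'$. For uniform $a'\in V^d$ we have $\E\psi=2^{-wd}$ and
\[
\E\psi^2\leq2^{-2wd}+2m2^{t+2w-D}\cdot2^{-wd}\leq(1+2^{-m^2})2^{-2wd}.
\]
By Chebyshev's inequality, $\psi(a')\geq2^{-wd-1}$ for all but an $\eta$ fraction of the tuples $a'$. For these, (R5) holds with probability at least $\psi(a')/(2m)$.
\end{proof}

\begin{lemma}\label{lem:disperse}
Let $L=13m^3$ and let $X\subseteq\Omega$ with $|X|\geq2^{-K/2}|\Omega|$. Then all but at most $2^{-m}|\Omega|$ vertices of $G$ have at least $2^{-L}|X|$ neighbours in $X$.
\end{lemma}
\begin{proof}
The product of the $m+4$ bounds in Lemma~\ref{lem:each} is $2^{-12m^3-O(m)}\geq2^{-L}$, and $L\leq K/2$. Expose the components of a uniformly random $x'\in\Omega$ one at a time. After each step, keep only those $x\in X$ which satisfy the corresponding condition. As long as each step keeps the fraction promised by Lemma~\ref{lem:each}, the current set has size at least $2^{-K}|\Omega|$. The next component is independent of this set, so the next step fails with probability at most $\eta$. Since $(m+4)\eta\leq2^{-m}$, the lemma follows.
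\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Choose $\omega_1,\dots,\omega_n\in\Omega$ uniformly and independently. Colour $ij$ red if $\omega_i\omega_j\in E(G)$, and blue otherwise. By Lemma~\ref{lem:triangle}, there is no red triangle.

Let $f=2^LK$ and $s=2^{14m^3}$. By the choice of $m$ we have $f<s\leq2^{-m}n$ and $(n+1)^f2^{-s}<1/2$. For $U\subseteq\Omega$, let $X(U)$ be the set of vertices of $G$ with no neighbour in $U$. Call $X(U)$ \emph{small} if $|X(U)|<2^{-K/2}|\Omega|$, in which case $|X(U)|<|\Omega|/n$. If $X(U)$ is not small, let $Z(U)$ be the exceptional set given for it by Lemma~\ref{lem:disperse}. Apply Lemma~\ref{lem:sample} once to the small sets $X(U)$ and once to the sets $Z(U)$, assigning the empty set to all other $U$. We can then fix an outcome such that, for every $J\subseteq[n]$ with $|J|\leq f$,
\begin{itemize}
\item if $X(\omega(J))$ is small, it contains $\omega_i$ for fewer than $s$ indices $i\notin J$;
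\item otherwise, $Z(\omega(J))$ contains $\omega_i$ for fewer than $6\cdot2^{-m}n$ indices $i\notin J$.
\end{itemize}

Suppose that all edges between disjoint sets $A,B\subseteq[n]$ are blue and that $|B|\geq7\cdot2^{-m}n$. We build $J\subseteq B$ greedily, starting from the empty set. As long as $|J|<f$ and $X(\omega(J))$ is not small, there is $i\in B\setminus J$ with $\omega_i\notin Z(\omega(J))$. Adding $i$ to $J$ multiplies $|X(\omega(J))|$ by at most $1-2^{-L}$. So after at most $f$ steps $X(\omega(J))$ is small. It contains $\omega(A)$, and therefore $|A|<s$.

Finally, a red neighbourhood is a blue clique, so by the previous paragraph every vertex has red degree less than $8\cdot2^{-m}n$. Hence there is no monochromatic $K_{a,b}$ with $a\geq s$ and $b\geq8\cdot2^{-m}n$. Since $m=(1+o(1))(2\log n)^{1/4}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
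If $F$ has a monochromatic triangle, then the colouring of Theorem~\ref{thm:2}, with the colours swapped if necessary, is a counterexample. Otherwise $F$ has at most five vertices, and each of its colour classes is bipartite or a $5$-cycle. So Lemma~\ref{lem:cfsss} applies to both colour classes, with a common constant $\eps_0$.

Take a colouring of $K_n$ with no copy of $F$. By Lemma~\ref{lem:rodl}, there is a set of $\Omega(n)$ vertices on which one colour, say red, has density at most $\eps_0/8$. Delete from this set the vertices whose red degree in it is more than twice the average. We are left with $n'=\Omega(n)$ vertices, on which the maximum red degree is less than $\eps_0n'$. Lemma~\ref{lem:cfsss} now gives a blue $K_{a,b}$ with $a\geq\eps_0(n')^{\eps_0}$ and $b\geq\eps_0n'$, as required.
\end{proof}

\section{Concluding remarks}

We have shown that a colouring with three or more colours can avoid a fixed pattern even though every set of $2^{(\log n)^{1/2+o(1)}}$ vertices spans all colours, and by~\cite{EH} the exponent $1/2$ is optimal. Our results do not settle the Erd\H{o}s--Hajnal conjecture for two colours. The additional colour is essential to our construction, since it absorbs the pairs that are not clean, and we have no control over the graph which these pairs form.

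The bound in Theorem~\ref{thm:1} has the same shape as the lower bound proved for two colours in~\cite{BNSS}. It would be interesting to know whether this is the truth for more colours.

\begin{problem}
Let $r\geq3$ and let $F$ be an $r$-coloured complete graph. Is there $\eps>0$ such that, for large $n$, every $r$-colouring of $K_n$ with no copy of $F$ has a set of $2^{\eps\sqrt{\log n\log\log n}}$ vertices which misses a colour?
\end{problem}

\end{document}
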